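# The Cooled Product-State Estimator for Dense Quantum Partition Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient algorithms that approximate a quantum partition function $Z$ to small relative error generally need high temperature or special structure. This paper introduces the Cooled Product-State Estimator (COPSE), a classical algorithm for dense (mean-field) $k$-local Hamiltonians on $n$ sites. It works at every fixed temperature, with no assumption on signs, symmetry or phase transitions. Like the Annealed Leap-Point Sampler, COPSE first makes the system colder, until an explicit approximation around each mode is accurate, and then returns to the target. We show that a bounded amount of cooling, in a bounded number of directions, is enough. This gives relative error $\varepsilon$ in randomised time $(n/\varepsilon)^{O(1)}$, or in deterministic time $n^{O(\log(2/\varepsilon))}$. Earlier polynomial-time algorithms for this class determine $\log Z$ only to within $\varepsilon n$. The result is applied to local thermal expectations and to sampling dense classical Markov random fields.

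## 1 Introduction

The equilibrium properties of a quantum system are encoded in its partition function. We absorb the inverse temperature and the usual minus sign into the Hamiltonian, and write $Z=\operatorname{tr}e^{H}$. The standard ways to compute $Z$ are Monte Carlo sampling and series expansion. Sampling is obstructed by multimodality and by the sign problem, while expansions fail at phase transitions.

Both difficulties occur in mean-field models. Fix integers $q,k\ge2$ and a real $\beta>0$. A Hamiltonian on $(\mathbb C^q)^{\otimes n}$ is called *dense* if
$$H=\sum_{X\subseteq[n],\ 1\le|X|\le k}H_X,\qquad \|H_X\|\le\beta\, n^{1-|X|},\tag{1}$$
where $H_X$ is Hermitian and acts on the sites in $X$. The terms are otherwise arbitrary, and may vanish. The parameter $\beta$ plays the role of inverse temperature, and this is the scaling at which energy and entropy compete.

For these Hamiltonians $\log Z$ can be approximated to within $\varepsilon n$ in polynomial time (Bravyi et al., 2022; Bergamaschi, 2023). That leaves $Z$ uncertain by an exponential factor, so it cannot give the relative weights of coexisting phases. Whether $Z$ itself can be approximated in polynomial time at every fixed $\beta$ has, to the best of our knowledge, remained open, even for quantum algorithms.

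This paper answers the question affirmatively with a classical algorithm, COPSE. In outline it resembles the Annealed Leap-Point Sampler (ALPS) of Tawn, Moores, Queniat and Roberts (2021), which handles a multimodal density by cooling it rather than heating it. The accompanying theory shows that cooling makes a product-state approximation accurate up to a constant factor, and that its effect can be removed by a stable extrapolation.

Section 2 reviews earlier work. Section 3 describes the components of COPSE and Section 4 assembles them. Section 5 states the estimates on which the method rests, and Section 6 states the main result, Theorem 6.1. Section 7 gives applications and Section 8 concludes. Proofs are in the Appendix.

## 2 Background and Motivation

Existing algorithms fall broadly into two groups.

The first is variational. Product states approximate the energy of dense Hamiltonians (Gharibian and Kempe, 2012; Brandão and Harrow, 2016). Related methods approximate the free energy, both classically (Risteski, 2016; Jain, Koehler and Mossel, 2018) and in the quantum case (Bravyi et al., 2022; Bergamaschi, 2023). They apply at all temperatures, but their error in $\log Z$ grows with $n$.

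The second group achieves small relative error under restrictions. Interpolation and cluster expansions work at high temperature (Barvinok, 2016; Harrow, Mehraban and Soleimanifar, 2020; Mann and Helmuth, 2021), including for long-range interactions (Sánchez-Segovia, Schneider and Alhambra, 2025). Certain ferromagnets are tractable at all temperatures (Bravyi and Gosset, 2017). For dense zero-field Ising models below the spectral threshold, Yi (2026) gives a deterministic fully polynomial scheme.

The closest result is that of Koehler, Lee and Risteski (2022). Their randomised algorithm for approximately low-rank Ising models covers the classical case $q=k=2$ of (1) at every fixed $\beta$. It relies on a quadratic energy and positive weights.

Heating does not remove the difficulty, since tempering mixes exponentially slowly even for the mean-field Potts model (Bhatnagar and Randall, 2016). ALPS suggests the opposite plan: cool until each mode has an accurate explicit approximation, preserve the weights of the modes while doing so, and carry the information back to the target.

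Our method resembles this plan, with two main differences. First, ALPS cools by raising the density to a power. For a Gaussian mode this amounts to multiplying by a Gaussian, and we cool in that form, as do Lee and Santana-Gijzen (2025). Second, no Markov chain is available for the return journey, because the weights in a quantum path integral need not be positive. We use analytic continuation instead.

Several ingredients are borrowed.

- Isolating a few large eigendirections follows Koehler, Lee and Risteski (2022).
- Fixing the time average of an observable is the centroid construction of Feynman and Kleinert (1986).
- The conjugation estimate in Appendix A.3 is the device of Koma and Tasaki (1992).
- Continuation from finitely many Taylor coefficients follows Barvinok (2016), although we continue the partition function itself and need no zero-free region.
- Rossi et al. (2017) argued that sampling a geometrically convergent diagrammatic series gives polynomial cost despite signs.

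## 3 Components of COPSE

COPSE requires the following choices:

- (3.1) the directions in which to cool;
- (3.2) the cooled Hamiltonians;
- (3.3) a product state approximating each cooled Hamiltonian;
- (3.4) an estimator of the error in that approximation;
- (3.5) a way to return to the target.

Throughout, $c$ and $C$ are positive constants that depend only on $q,k,\beta$ unless indicated otherwise. They may change from line to line. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.

### 3.1 Choice of cooling directions

Let $D=q^2-1$, and fix a basis $\sigma_1,\dots,\sigma_D$ of the traceless Hermitian $q\times q$ matrices with $\|\sigma_a\|\le1$. For $\alpha=(i,a)$ in $\mathcal I=[n]\times[D]$, let $\sigma_\alpha$ be $\sigma_a$ acting on site $i$. Call a polynomial on $\mathbb R^{\mathcal I}$ *multilinear* if each monomial contains at most one variable from each site.

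After discarding a known multiple of the identity, $H=h(\sigma)$ for a real multilinear polynomial $h$ of degree at most $k$. A monomial on $j$ sites receives contributions from at most $n^{s-j}$ sets $X$ of size $s$, so its coefficient is $O(n^{1-j})$. Hence there is a constant $B\ge1$ such that
$$|\partial_{\alpha_1}\cdots\partial_{\alpha_j}h(x)|\le Bn^{1-j}\qquad\text{for }1\le j\le k\text{ and }x\in\mathcal Q:=[-3D,3D]^{\mathcal I}.\tag{2}$$
Put $T=DB$, so that $\|\nabla^2h\|\le T$ on $\mathcal Q$.

**Lemma 3.1 (Cooling directions).** *For each $\delta>0$ one can compute in polynomial time orthonormal vectors $u_1,\dots,u_r\in\mathbb R^{\mathcal I}$, with $r\le C_\delta$ and $\|u_l\|_\infty\le C_\delta n^{-1/2}$, such that*
$$\nabla^2h(x)-\sum_{l=1}^rt_lu_lu_l^{\top}\preceq2\delta I\qquad\text{for all }x\in\mathcal Q,\ t\in[T,2T]^r .$$

*Proof.* See Appendix A.1. ∎

We fix $\delta=\delta_0/4$, where $\delta_0$ is the constant of Lemma A.2. Define the collective observables $S_l=\sum_\alpha u_{l,\alpha}\sigma_\alpha$. They satisfy $\|S_l\|\le\sqrt{Dn}$.

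### 3.2 Cooled Hamiltonians

**Definition 3.2.** Let $Y=\sqrt{Dn}+\sqrt n$. For $0\le l\le r$, $t\in[T,2T]^l$ and $y\in[-Y,Y]^l$, set
$$H_{t,y}=H-\frac12\sum_{j=1}^lt_j(S_j-y_j)^2,\qquad F_l(t)=\prod_{j=1}^l\sqrt{\frac{t_j}{2\pi}}\int_{[-Y,Y]^l}\operatorname{tr}e^{H_{t,y}}\,dy .$$

Thus $F_0=Z$ is the target, and $l=r$ is the coldest level. Integrating over the centre $y$ removes the need to locate modes.

If $H$ and the $S_j$ all commute, the Gaussian normalisation preserves the weight of every eigenstate, apart from a negligible truncation error. This is the role played by Hessian-adjusted tempering in ALPS. In general they do not commute, and $F_l$ differs from $Z$.

### 3.3 Choice of product state

At the coldest level put
$$h_{t,y}(x)=h(x)-\tfrac12\sum_{l=1}^rt_l(\langle u_l,x\rangle-y_l)^2 .$$
For $f\in\mathbb R^{\mathcal I}$, let $\rho_f$ be the product state proportional to $\exp(\sum_\alpha f_\alpha\sigma_\alpha)$. Its mean $m(f)$ has entries $\operatorname{tr}\rho_f\sigma_\alpha$.

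Let $\kappa=D(3T+2)$. Starting from $f=0$, iterate
$$f\leftarrow\frac{\nabla h_{t,y}(m(f))+\kappa f}{1+\kappa}\tag{3}$$
until the residual $b=\nabla h_{t,y}(m(f))-f$ satisfies $|b|\le n^{-1/2}$.

Write $\rho$ and $m$ for the resulting state and mean, and put $\hat\sigma_\alpha=\sigma_\alpha-m_\alpha$. Let $\operatorname{Ent}$ denote von Neumann entropy. Since $\log\rho=\sum_\alpha f_\alpha\hat\sigma_\alpha-\operatorname{Ent}(\rho)$, Taylor expansion about $m$ gives
$$H_{t,y}=\Psi+\log\rho+R,\qquad\Psi=h_{t,y}(m)+\operatorname{Ent}(\rho),$$
where
$$R=\sum_\alpha b_\alpha\hat\sigma_\alpha+\sum_{j=2}^k\frac1{j!}\sum_{\alpha_1,\dots,\alpha_j}\partial_{\alpha_1}\cdots\partial_{\alpha_j}h_{t,y}(m)\,\hat\sigma_{\alpha_1}\cdots\hat\sigma_{\alpha_j}.\tag{4}$$
In (4), words of length $1$ have coefficients at most $n^{-1/2}$ in modulus. Words of length $j\ge2$ have coefficients at most $Cn^{1-j}$.

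### 3.4 Design of the correction

Define
$$\varphi(w)=\operatorname{tr}\exp(\log\rho+wR)=\sum_{p\ge0}c_pw^p .$$
Then $\operatorname{tr}e^{H_{t,y}}=e^{\Psi}\varphi(1)$. The factor $e^\Psi$ is the counterpart of the Laplace weight of a mode, and $\varphi(1)$ is its correction. The coefficients $c_p$ are correlation functions of a product state. We estimate $O(\log(2/\varepsilon))$ of them, and recover $\varphi(1)$ from the linear formula in Lemma A.3(i).

### 3.5 Return to the target

We remove one cooling direction at a time. To obtain $F_{l-1}(t)$, we evaluate $F_l(t,s)$ at several values $s\in[T,2T]$ and extrapolate to $s=0$ by Lemma A.3(ii). The system is never evaluated at a warmer level than these.

## 4 COPSE: The procedure

Given $H$ and $\varepsilon$, compute $u_1,\dots,u_r$. Then estimate $F_0$ by the following recursion.

1. To estimate $F_{l-1}(t)$ for $l\le r$, estimate $F_l(t,s)$ at the extrapolation nodes and combine the results, as in (3.5).
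2. To estimate $F_r(t)$, lay a grid on $[-Y,Y]^r$. At each grid point:
   - (a) compute $\rho$ and $\Psi$, as in (3.3);
   - (b) estimate $\varphi(1)$, as in (3.4).
3. Use the values $e^\Psi\varphi(1)$ in a Riemann sum for $F_r(t)$.

The accuracy required at each stage is specified in Appendix A.5.

## 5 Theoretical Underpinnings of COPSE

### 5.1 Accuracy at the Coldest Level

The first result shows that a cooling strength independent of $n$ suffices. It holds uniformly over $y$, so degenerate and competing modes need no special treatment.

**Theorem 5.1 (Accuracy at the coldest level).** *Let $t\in[T,2T]^r$ and $y\in[-Y,Y]^r$. The iteration (3) stops within $Cn^2$ steps. Moreover,*
$$\varphi(1)\ge C^{-1},\qquad|\varphi(w)|\le C\quad\text{whenever }-c\le\operatorname{Re}w\le2 .$$

*Proof.* See Appendix A.2. ∎

### 5.2 Removing the Cooling

The second result replaces exact preservation of weights.

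**Theorem 5.2 (Return to the target).** *Let $H'$ be a real constant plus a sum of Hermitian terms, each acting on at most $k$ sites, whose norms sum to at most $Jn$. Let $S=\sum_is_i$, where $s_i$ is Hermitian, acts on site $i$, and has norm at most $Jn^{-1/2}$. Put $Z'=\operatorname{tr}e^{H'}$ and*
$$G(t)=\sqrt{\frac t{2\pi}}\int_{\mathbb R}\operatorname{tr}\exp\Big(H'-\frac t2(S-y)^2\Big)dy,\qquad t>0 .$$
*Then $G(t)\le Z'$ for $t>0$, and $G$ extends to an entire function with $G(0)=Z'$. There is $a>0$, depending only on $q,k,J$, such that $|G(t)|\le2Z'$ in the wedge $|\arg(t+a)|<\pi/4$.*

*Proof.* See Appendix A.3. ∎

**Remark.** The point $t=0$ lies in the interior of the wedge, and $a$ does not depend on $n$. This is so even when $H'$ is critical. It is the reason that logarithmically many extrapolation nodes are enough.

### 5.3 Estimating the Coefficients

**Proposition 5.3.** *Let $1\le p\le n/k$. One can sample in polynomial time a random variable with mean $c_p$ and modulus at most $C^p$. One can also compute $c_p$ deterministically in time $n^{O(p)}$.*

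*Proof.* See Appendix A.4. ∎

The bound $C^p$ does not depend on $n$. Cancellation between signs therefore costs only a power of $1/\varepsilon$.

## 6 Computational Complexity of COPSE

We count operations on real numbers. Elementary functions, uniform random numbers and the diagonalisation of Hermitian matrices are treated as polynomial-time primitives.

**Theorem 6.1 (Main result).** *Fix $q,k,\beta$. Given $H$ as in (1) with $n\ge2$, and $\varepsilon,\eta\in(0,1)$, a number $\widehat Z$ satisfying $|\widehat Z-Z|\le\varepsilon Z$ can be computed*

*(i) with probability at least $1-\eta$, by a classical randomised algorithm in time $(2n/\varepsilon)^{C}\log(2/\eta)$;*

*(ii) by a deterministic algorithm in time $n^{C\log(2/\varepsilon)}$.*

*Proof.* See Appendix A.5. ∎

Part (i) is a fully polynomial randomised approximation scheme. Part (ii) is polynomial for each fixed $\varepsilon$. The exponent $C$ grows very quickly with $\beta$, since each of the $r$ extrapolations raises $1/\varepsilon$ to a constant power. We have not tried to optimise it.

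**Remark (A restriction on $\beta$ is necessary).** For any fixed $\gamma>0$, allowing $\beta\le n^\gamma$ makes the problem NP-hard, by a standard padding argument. Take a graph with $N$ vertices and edge set $E$. Replace each vertex by a block of $n/N$ qubits, where $n$ is a polynomially large multiple of $N$ with $n^\gamma\ge N^2$. Couple all pairs in adjacent blocks by $-(N^2/n)\sigma^z\otimes\sigma^z$.

The energy is multilinear in the block magnetisations, so the largest eigenvalue of $H$ is $n(2\,\mathrm{maxcut}-|E|)$. It differs from $\log Z$ by at most $n\log2$. A factor-two approximation to $Z$ thus determines the maximum cut.

## 7 Applications of COPSE

Theorem 6.1 covers Heisenberg models with arbitrary couplings of order $1/n$ and either sign, with arbitrary bounded local fields. It also covers their many-body analogues. We give two further consequences.

### 7.1 Example 1: Local thermal expectations

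**Corollary 7.1.** *Fix $\ell$. If $O$ is Hermitian, acts on $\ell$ sites and has $\|O\|\le1$, then $\operatorname{tr}(Oe^H)/Z$ can be estimated to within $\varepsilon$ in randomised time polynomial in $n$ and $1/\varepsilon$.*

*Proof.* Merge the $\ell$ sites into one. Pad every other site with idle factors so that all sites have dimension $q^\ell$, which multiplies $Z$ by a known number. For $0\le s\le1$, the Hamiltonian $H+sO$ then satisfies (1) with constant $2^\ell\beta+1$.

The function $\Lambda(s)=\log\operatorname{tr}e^{H+sO}$ has $\Lambda'(0)=\operatorname{tr}(Oe^H)/Z$ and $0\le\Lambda''\le1$. Estimate $\Lambda(0)$ and $\Lambda(\varepsilon)$ to within $\varepsilon^2/4$ and take the difference quotient. ∎

### 7.2 Example 2: Dense Markov random fields

A diagonal $H$ defines a classical distribution on $[q]^n$ proportional to $e^{H(x)}$.

**Corollary 7.2.** *For diagonal $H$ satisfying (1), this distribution can be sampled to total variation error $\varepsilon$ in time polynomial in $n$ and $1/\varepsilon$.*

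*Proof.* Fixing any set of spins leaves, up to a known constant, a Hamiltonian satisfying (1) on the remaining sites with constant $k\beta$. Theorem 6.1 therefore estimates each one-site conditional distribution to error $\varepsilon/(2n)$, with failure probability $\varepsilon/(2n)$. Sample the spins in order, as in Jerrum, Valiant and Vazirani (1986). ∎

This extends the dense case of Koehler, Lee and Risteski (2022) to all alphabets and all interaction orders.

## 8 Conclusion and Further Work

Dense quantum partition functions can be approximated classically in polynomial time at every fixed temperature. Cooling a bounded number of collective observables makes a product state accurate up to a constant factor. Both the remaining correction and the effect of cooling are bounded analytic functions on domains that do not depend on $n$.

The result concerns complexity, and we make no claim of practical efficiency. Natural next steps are a reasonable dependence on $\beta$ and a deterministic fully polynomial scheme. Couplings of order $n^{-1/2}$, as in spin glasses, are outside the scope of the method.

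## Appendix A Proofs

We use the following standard facts (Bhatia, 1997; Carlen, 2010; Watrous, 2018). Here $\|\cdot\|_p$ is the Schatten norm and $\operatorname{Re}X=(X+X^*)/2$.

- **(M1)** On Hermitian matrices, $X\mapsto\operatorname{tr}e^X$ is convex and monotone.
- **(M2)** For Hermitian $X,X'$, $\operatorname{tr}e^{X+X'}\le\operatorname{tr}(e^Xe^{X'})$ (Golden–Thompson).
- **(M3)** For a faithful state $\rho$ and Hermitian $R$, $\operatorname{tr}e^{\log\rho+R}\ge e^{\operatorname{tr}\rho R}$ (Peierls–Bogoliubov).
- **(M4)** For any square $X$ and $p\ge1$, $\|e^X\|_p\le\|e^{\operatorname{Re}X}\|_p$. In particular $|\operatorname{tr}e^X|\le\operatorname{tr}e^{\operatorname{Re}X}$.
- **(M5)** If $\sum_j1/p_j=1$, then $|\operatorname{tr}\prod_jX_j|\le\prod_j\|X_j\|_{p_j}$ (Hölder).
- **(M6)** Relative entropy satisfies $\mathrm{KL}(\rho'\|\rho)\ge\frac12\|\rho'-\rho\|_1^2$ (Pinsker).

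### A.1 Auxiliary Results

**Proof of Lemma 3.1.** Regard $\nabla^jh(0)$ as an $\mathcal I\times\mathcal I^{j-1}$ matrix $A_j$, and put $W=\sum_{j=2}^kn^{j-2}A_jA_j^\top$. By (2), the entries of $W$ are at most $C/n$ in modulus. So $\operatorname{tr}W\le C$, and each row has norm at most $Cn^{-1/2}$. For $x\in\mathcal Q$,
$$|\nabla^2h(x)v|\le\sum_{j=2}^k|A_j^\top v|\,|x|^{j-2}\le C_1(v^\top Wv)^{1/2}.$$

Let the $u_l$ be the eigenvectors of $W$ with eigenvalue above $(\delta/C_1)^2$. The trace bound gives $r\le C_\delta$. The eigenvalue equation and the row bound give $\|u_l\|_\infty\le C_\delta n^{-1/2}$.

Write $v=v'+v''$, with $v'$ in the span of the $u_l$ and $v''$ orthogonal to it. Then $|\nabla^2h(x)v''|\le\delta|v''|$, so
$$v^\top\nabla^2h(x)v\le T|v'|^2+2\delta|v'||v''|+\delta|v''|^2\le T|v'|^2+2\delta|v|^2 .$$
Since $\sum_lt_l\langle u_l,v\rangle^2\ge T|v'|^2$, the claim follows. ∎

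Call a sequence of sites *repeating* if no site occurs in it exactly once.

**Lemma A.1 (Counting).** *Let $2\le M\le n$ and $d=\lfloor M/2\rfloor$. The number of repeating sequences in $[n]^M$ is at most $\binom nd d^M$, and $\binom nd d^M\le(2nM)^{M/2}$.*

*Proof.* A repeating sequence takes at most $d$ values. Also $\binom nd\le(2en/M)^{M/2}$ and $d\le M/2$. ∎

**Lemma A.2 (Exponential moments).** *There is $\delta_0>0$, depending only on $q,k,B$, with the following property. Let $z=(z_1,\dots,z_n)$ have independent centred blocks $z_i\in\mathbb R^D$ with $|z_i|\le2D$. Let $g$ be a real polynomial of degree at most $k$ such that*

- *$g(0)=0$ and $|\nabla g(0)|\le2$;*
- *the entries of $\nabla^2g(0)$ are at most $A/n$ in modulus;*
- *the entries of $\nabla^jg(0)$ are at most $2Bn^{1-j}$ in modulus, for $j\ge3$;*
- *$\nabla^2g\preceq\delta_0I$ on $[-2D,2D]^{\mathcal I}$.*

*Then $\mathbb Ee^{g(z)}\le C_A$, where $C_A$ depends only on $q,k,B,A$.*

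It is essential that $\delta_0$ does not depend on $A$, because $A$ will depend on $\delta_0$.

*Proof.* Write $g=g_1+g_2+g_3$ for the parts of degree $1$, degree $2$ and degree at least $3$. With $s=2D$, Hoeffding's lemma gives
$$\mathbb Ee^{\langle v,z\rangle}\le e^{s^2|v|^2/2}.\tag{5}$$
Hence $\mathbb Ee^{3g_1}\le C$.

*The quadratic part.* We use the decoupling argument of Rudelson and Vershynin (2013). Let $K=\nabla^2g(0)$, so $\|K\|_F\le DA$. Write $K=K'-N$, where $-N$ is the spectral part of $K$ with eigenvalues below $-\delta_0$. Then
$$\|K'\|\le\delta_0,\qquad N\succeq0,\qquad\operatorname{tr}N\le\|K\|_F^2/\delta_0,\qquad g_2\le\tfrac12z^\top K'z .$$
The diagonal blocks $K'_{ii}=K_{ii}+N_{ii}$ contribute at most $C_A$ to $z^\top K'z$.

Let $V\subseteq[n]$ be a uniformly random subset, and let $z_V$ be $z$ with the blocks outside $V$ set to zero. The off-diagonal blocks contribute $4\,\mathbb E_V[z_V^\top K'z_{V^c}]$. By Jensen's inequality it suffices to treat a fixed $V$. For a standard Gaussian vector $\xi$, two applications of (5) give
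$$\mathbb Ee^{6z_V^\top K'z_{V^c}}\le\mathbb Ee^{18s^2|K'z_{V^c}|^2}=\mathbb Ee^{6s\langle\xi,K'z_{V^c}\rangle}\le\mathbb Ee^{18s^4|K'\xi|^2}=\det(I-36s^4K'^2)^{-1/2}.$$
If $36s^4\delta_0^2\le1/2$, this is at most $\exp(36s^4\|K\|_F^2)$. Thus $\mathbb Ee^{3g_2}\le C_A$.

*The higher-order part.* Let $p\le n/k$ be even, and expand the $p$th moment of the part of degree $j\ge3$. Only repeating sequences of sites contribute. By Lemma A.1, the $L^p$ norm of this part is at most
$$Cn^{1-j}(np)^{j/2}=Cn(p/n)^{j/2}.$$
Summing over $j$ gives $\|g_3\|_{L^p}\le Cp^{3/2}n^{-1/2}$. Take $p=2\lceil4x\rceil$, which lies in $[8x,10x]$ for $x\ge1$. Markov's inequality gives a constant $c_1>0$, depending only on $q,k,B$, such that
$$\mathbb P(|g_3|\ge x)\le\big(C\sqrt{x/n}\big)^p\le e^{-8x}\qquad(1\le x\le c_1n).\tag{6}$$

*Conclusion.* Require also $\delta_0\le c_1/D^2$. Taylor's theorem gives the deterministic bound
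$$g(z)\le2|z|+\tfrac12\delta_0|z|^2\le4D\sqrt n+2c_1n .$$
This proves the lemma if $c_1n<1$. Otherwise (6) shows that the event $|g_3|>c_1n$ contributes at most $\exp(4D\sqrt n-6c_1n)\le C$ to $\mathbb Ee^g$. On its complement, (6) gives $\mathbb E[e^{3|g_3|};\,|g_3|\le c_1n]\le C$. Hölder's inequality with three equal exponents finishes the proof. ∎

**Lemma A.3 (Continuation).** *Let $\Omega$ be a vertical strip or a wedge $|\arg(w+a)|<\pi/4$ with $a$ real. Let $x_0,x_1\in\Omega$ be real, and let $\ell>0$. There are $\theta<1$ and $C$, depending only on these data, with the following property.*

*For each $p\ge1$ one can compute, in time polynomial in $p$, nodes $\tau_j\in[x_0-\ell,x_0+\ell]$ and weights with $\sum|a_j|\le C^p$ and $\sum|b_j|\le C^p$. Every holomorphic $\phi$ on $\Omega$ with $|\phi|\le K$ then satisfies*
$$\text{(i)}\ \ \Big|\phi(x_1)-\sum_{j=0}^pa_j\frac{\phi^{(j)}(x_0)}{j!}\Big|\le CK\theta^p,\qquad\text{(ii)}\ \ \Big|\phi(x_1)-\sum_{j=0}^pb_j\phi(\tau_j)\Big|\le CK\theta^p .$$

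*Proof.* We may assume $x_1\ne x_0$. Choose a conformal map $\psi$ from the unit disc onto $\Omega$, real on the real axis, with $\psi(0)=x_0$. It is obtained from $\arctan\zeta$ or $\sqrt{(1+\zeta)/(1-\zeta)}$ by composing with real Möbius and affine maps. Put $\zeta_*=\psi^{-1}(x_1)$.

For (i), truncate the Taylor series of $\phi\circ\psi$ at degree $p$ and evaluate it at $\zeta_*$. The error is at most $K|\zeta_*|^{p+1}/(1-|\zeta_*|)$. The weight $a_j$ is the value at $\zeta_*$ of the degree-$p$ truncation of $(\psi-x_0)^j$. Cauchy's estimate on the circle of radius $|\zeta_*|$ gives $|a_j|\le(p+1)C^j$.

For (ii), choose $\omega>0$ so small that $\psi([0,\omega])\subseteq[x_0-\ell,x_0+\ell]$ and
$$\theta:=\frac{|\zeta_*|+\omega}{1-\omega}<1 .$$
Interpolate $\phi\circ\psi$ at $\zeta_j=j\omega/p$ for $0\le j\le p$, and put $\tau_j=\psi(\zeta_j)$. Hermite's contour formula, on circles of radius tending to $1$, bounds the error at $\zeta_*$ by $K\theta^{p+1}/(1-|\zeta_*|)$. The Lagrange weights satisfy
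$$|b_j|\le\frac{(p/\omega)^p}{j!\,(p-j)!},$$
so their moduli sum to at most $(2e/\omega)^p$. ∎

### A.2 Proof of Theorem 5.1

**The iteration stops.** On $[-1,1]^{\mathcal I}$ we have
$$|h_{t,y}|\le Cn,\qquad|\nabla h_{t,y}|\le C\sqrt n,\qquad\|\nabla^2h_{t,y}\|\le3T .$$
Let $\rho_s,m_s,b_s$ be the state, mean and residual after $s$ steps, and put $\Delta_s=m_{s+1}-m_s$.

The update (3) is a step of entropic mirror ascent. By the Gibbs variational principle, $\rho_{s+1}$ maximises
$$\langle\nabla h_{t,y}(m_s),m'\rangle+\operatorname{Ent}(\rho')-\kappa\,\mathrm{KL}(\rho'\|\rho_s)$$
over states $\rho'$, where $m'$ is the mean of $\rho'$. Applying (M6) at each site gives $\mathrm{KL}(\rho_{s+1}\|\rho_s)\ge|\Delta_s|^2/(2D)$. Comparison with $\rho'=\rho_s$ therefore gives
$$\langle\nabla h_{t,y}(m_s),\Delta_s\rangle+\operatorname{Ent}(\rho_{s+1})-\operatorname{Ent}(\rho_s)\ge(3T/2+1)|\Delta_s|^2 .$$

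By the Hessian bound, $h_{t,y}(m_s)+\operatorname{Ent}(\rho_s)$ increases by at least $|\Delta_s|^2$ at each step. Its range is at most $Cn$, so $\sum_s|\Delta_s|^2\le Cn$. Also
$$b_{s+1}=\frac\kappa{1+\kappa}b_s+\nabla h_{t,y}(m_{s+1})-\nabla h_{t,y}(m_s).$$
Taking $\ell^2$ norms in $s$ gives
$$\Big(\sum_s|b_s|^2\Big)^{1/2}\le(1+\kappa)\big(|b_0|+3T\sqrt{Cn}\big)\le C\sqrt n .$$
Hence $|b_s|^2\le1/n$ for some $s\le Cn^2$.

**The lower bound.** Put $g(z)=h_{t,y}(m+z)-h_{t,y}(m)-\langle f,z\rangle$, and let $g^\circ$ be its multilinear part. The only non-multilinear terms are the same-site terms of the cooling. Thus
$$R-g^\circ(\hat\sigma)=-\frac12\sum_lt_l\sum_i\Big(\sum_au_{l,(i,a)}\hat\sigma_{(i,a)}\Big)^2 .$$
Since $|u_l|=1$, this operator has norm at most $C$. For the same reason, $|g(z)-g^\circ(z)|\le C$ whenever every block of $z$ has norm at most $2D$.

As $\rho$ is a product state and each $\hat\sigma_\alpha$ is centred, $\operatorname{tr}\rho\,g^\circ(\hat\sigma)=0$. By (M3), $\varphi(1)\ge e^{\operatorname{tr}\rho R}\ge C^{-1}$.

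**The upper bound.** By (M4) it suffices to bound $\varphi(\lambda)$ for real $\lambda\in[-c,2]$. We reduce this to a classical expectation by measuring each site in a random basis.

For $\mathbf a\in[D]^n$, define the commuting operators
$$\zeta^{\mathbf a}_{(i,a)}=D\,\mathbf 1\{a=a_i\}\,\hat\sigma_{(i,a)} .$$
Let $\mathbf a$ be uniformly random. A monomial on $j$ distinct sites survives with probability $D^{-j}$ and is then multiplied by $D^j$. Hence $\mathbb E_{\mathbf a}\,g^\circ(\zeta^{\mathbf a})=g^\circ(\hat\sigma)$. By (M1) and (M2),
$$\varphi(\lambda)\le C\,\mathbb E_{\mathbf a}\operatorname{tr}\exp\big(\log\rho+\lambda g^\circ(\zeta^{\mathbf a})\big)\le C\,\mathbb E_{\mathbf a}\operatorname{tr}\big(\rho\,e^{\lambda g^\circ(\zeta^{\mathbf a})}\big).$$

The last trace equals $\mathbb Ee^{\lambda g^\circ(z)}$, where $z$ is the outcome of measuring $\zeta^{\mathbf a}$ in the state $\rho$. The blocks of $z$ are independent and centred, with $|z_i|\le2D$. We may replace $g^\circ$ by $g$ at the cost of a constant factor.

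It remains to check that Lemma A.2 applies to $\lambda g$. Its first three hypotheses follow from $|b|\le1$, the bound (2) and Lemma 3.1, with $A$ a constant. For the fourth, note that $m+[-2D,2D]^{\mathcal I}\subseteq\mathcal Q$.

- If $0\le\lambda\le2$, Lemma 3.1 gives $\nabla^2(\lambda g)\preceq4\delta I=\delta_0I$.
- If $-c\le\lambda\le0$, where $c=\min(1,\delta_0/(3T))$, then $\|\nabla^2(\lambda g)\|\le3Tc\le\delta_0$.

Thus $\varphi(\lambda)\le C$. ∎

### A.3 Proof of Theorem 5.2

In this proof, constants depend only on $q,k,J$. The constant term of $H'$ multiplies $G$ and $Z'$ equally, so we drop it.

**The right half-plane.** By (M2), $G(t)\le Z'$ for $t>0$. For $\operatorname{Re}t>0$ the defining integral converges, and (M4) gives
$$|G(t)|\le\Big(\frac{|t|}{\operatorname{Re}t}\Big)^{1/2}G(\operatorname{Re}t)\le\Big(\frac{|t|}{\operatorname{Re}t}\Big)^{1/2}Z'.\tag{7}$$

**A path representation.** Work in a product basis that diagonalises $S$. Define a complex measure $\nu$ on step functions $s:[0,1]\to\operatorname{spec}S$ as follows. Choose $N\ge0$, times $0<\tau_1<\dots<\tau_N<1$, and basis states $x_0,\dots,x_N=x_0$. The weight is $\prod_{i=1}^N\langle x_{i-1}|H'|x_i\rangle\,d\tau_i$. On the successive intervals, the path takes the eigenvalues of $S$ at $x_0,\dots,x_N$.

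Dyson's expansion in $H'$ gives, for any function $V$,
$$\operatorname{tr}e^{H'+V(S)}=\int\exp\Big(\int_0^1V(s(\tau))\,d\tau\Big)d\nu .$$
It also shows that inserting $e^{\lambda S}$ at time $\tau$ in $\operatorname{tr}e^{H'}$ multiplies the integrand by $e^{\lambda s(\tau)}$.

The absolute row sums of $H'$ are at most $q^kJn$, and $Z'\ge q^ne^{-Jn}$. So the total variation of $\nu$ is at most $e^{Cn}Z'$.

Take $V(s)=-t(s-y)^2/2$ and integrate over $y$. This gives
$$G(t)=\int e^{-tv/2}\,d\nu,\qquad v=\frac12\int_0^1\!\!\int_0^1\big(s(\tau)-s(\tau')\big)^2d\tau\,d\tau'\in[0,J^2n].\tag{8}$$
Hence $G$ is entire and $G(0)=Z'$.

**Moments of $v$.** We claim that
$$\Big|\int v^j\,d\nu\Big|\le(Cj)^jZ'\qquad(j\ge1).\tag{9}$$
For $j>n$ this follows from the bounds on $v$ and on the total variation. Suppose then that $j\le n$.

For real $x$, the Hermitian part of $e^{xS}H'e^{-xS}$ is $\cosh(x\operatorname{ad}_S)H'$, where $\operatorname{ad}_S=[S,\cdot\,]$. The term linear in $x$ has dropped out. On operators supported on a fixed set of at most $k$ sites, $\operatorname{ad}_S$ has norm at most $2kJn^{-1/2}$. For $|x|\le\sqrt n$ it follows that
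$$\big\|\operatorname{Re}(e^{xS}H'e^{-xS})-H'\big\|\le Jn\big(\cosh(2kJx/\sqrt n)-1\big)\le Cx^2 .$$
By (M4), (M1) and unitary invariance, for $0<\Delta\le1$ and complex $\gamma$ with $|\gamma|\le\sqrt n$,
$$\big\|e^{\gamma S}e^{\Delta H'}e^{-\gamma S}\big\|_{1/\Delta}\le\big(e^{C|\gamma|^2}Z'\big)^\Delta.\tag{10}$$

Fix distinct times $\tau_1,\tau_1',\dots,\tau_j,\tau_j'$. For $\lambda\in\mathbb C^j$ put
$$\Gamma(\lambda)=\int\exp\Big(\sum_{i=1}^j\lambda_i\big(s(\tau_i)-s(\tau_i')\big)\Big)d\nu .$$
These times cut $[0,1]$ into intervals of lengths $\Delta_0,\dots,\Delta_{2j}$. The inserted exponents sum to zero, so telescoping gives
$$\Gamma(\lambda)=\operatorname{tr}\prod_{i=0}^{2j}e^{\gamma_iS}e^{\Delta_iH'}e^{-\gamma_iS}.$$
Here $\gamma_i$ is the sum of the first $i$ inserted exponents, and $|\gamma_i|\le\|\lambda\|_1$.

On the torus $|\lambda_i|=j^{-1/2}$ we have $\|\lambda\|_1=\sqrt j\le\sqrt n$. There (M5) and (10) give $|\Gamma|\le e^{Cj}Z'$. By Cauchy's estimate,
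$$\Big|\int\prod_{i=1}^j\big(s(\tau_i)-s(\tau_i')\big)^2d\nu\Big|=\big|\partial_1^2\cdots\partial_j^2\Gamma(0)\big|\le2^jj^je^{Cj}Z'.$$
Integrating over the times proves (9).

**The wedge.** Expanding the exponential in (8) and using (9) gives $|G(t)|\le2Z'$ for $|t|\le c$. Put $a=c/10$, and let $t$ lie in the wedge with $|t|\ge c$. Then $\operatorname{Re}t>-a$ and $|\operatorname{Im}t|<\operatorname{Re}t+a$.

If $\operatorname{Re}t<|t|/2$, we would have $|\operatorname{Re}t|\le0.5|t|$ and $|\operatorname{Im}t|\le0.6|t|$, which is impossible. So $\operatorname{Re}t\ge|t|/2$, and (7) gives $|G(t)|\le\sqrt2Z'$. ∎

### A.4 Proof of Proposition 5.3

Dyson's expansion in $R$ gives
$$c_p=\int_{0\le\tau_1\le\dots\le\tau_p\le1}\operatorname{tr}\big(\rho^{\tau_1}R\rho^{\tau_2-\tau_1}R\cdots R\rho^{1-\tau_p}\big)\,d\tau .$$
Substitute (4). A term consists of $p$ words, of lengths $j_1,\dots,j_p$ and total length $M\le kp\le n$.

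Apart from its coefficients, the trace of a term factorises over sites, and has modulus at most $2^M$ by (M5). It vanishes unless its sequence of $M$ sites is repeating. Indeed, a site occurring once contributes the factor $\operatorname{tr}\rho\hat\sigma_\alpha=0$.

Choose the times uniformly from the simplex. Choose the lengths and the $M$ labels in $[D]$ uniformly. If $M=1$, output zero. Otherwise choose a uniformly random set of $d=\lfloor M/2\rfloor$ sites, and draw the $M$ sites independently and uniformly from it. A given sequence with $d'\le d$ distinct sites has probability
$$\binom{n-d'}{d-d'}\binom nd^{-1}d^{-M}\ge(2nM)^{-M/2},$$
by Lemma A.1. Every repeating sequence is of this kind.

Output the chosen term divided by its sampling density. The result has mean $c_p$. The coefficient of a word of length $j$, multiplied by $(nM)^{j/2}$, is at most $\sqrt M$ if $j=1$. It is at most $Cn(M/n)^{j/2}\le CM$ if $j\ge2$. So the output has modulus at most
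$$\frac{k^p\,C^{M}\,(CM)^p}{p!}\le C^p .$$

For the deterministic computation, enumerate all $n^{O(p)}$ terms. Expanding in the eigenbases of the at most $M$ sites involved turns each into $q^{O(M)}$ integrals of an exponential of a linear form over the simplex. Each such integral is a divided difference of the exponential function, and is computed explicitly. ∎

### A.5 Main result

**Proof of Theorem 6.1.** If $\log(2/\varepsilon)>cn$, diagonalise $H$ directly, in time $q^{O(n)}=(2/\varepsilon)^{O(1)}$. Assume otherwise.

Every accuracy used below is at least $(\varepsilon/2)^C$, and every degree $p$ is at most $C\log(2/\varepsilon)$. By choosing $c$ small, we may assume that $p\le n/k$ throughout and that $2e^{-n/2}$ is below every accuracy used.

**The coldest level.** We estimate $F_r(t)$ to relative error $\varepsilon'$. For each $l$,
$$\big|\partial_{y_l}\log\operatorname{tr}e^{H_{t,y}}\big|\le t_l\|S_l-y_l\|\le C\sqrt n .$$
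A grid of spacing $c\varepsilon'/\sqrt n$ therefore gives a Riemann sum with relative error at most $\varepsilon'/3$. It has $(Cn/\varepsilon')^r$ points.

At each point we compute $\rho$ and $\Psi$. Apply Lemma A.3(i) to $\varphi$ on the strip of Theorem 5.1, with $x_0=0$, $x_1=1$ and $p=O(\log(2/\varepsilon'))$. Since $\varphi(1)\ge C^{-1}$, we obtain $\varphi(1)$ to relative error $\varepsilon'/3$ once $c_1,\dots,c_p$ are known to within $\varepsilon'C^{-p}$.

By Proposition 5.3 and Hoeffding's inequality, this takes $(2/\varepsilon')^C\log(2/\eta')$ samples, with failure probability $\eta'$. Alternatively, it takes deterministic time $n^{O(p)}$.

**Removing one direction.** Fix $1\le l\le r$ and $t\in[T,2T]^{l-1}$. For $y\in[-Y,Y]^{l-1}$, the pair $H'=H_{t,y}$, $S=S_l$ satisfies the hypotheses of Theorem 5.2 with a constant $J$. This follows from (1), Lemma 3.1 and the bounds $\|u_j\|_1\le\sqrt{Dn}$ and $Y\le C\sqrt n$.

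Let $G_y$ be the corresponding function, and put
$$\bar G(s)=\prod_{j<l}\sqrt{\frac{t_j}{2\pi}}\int_{[-Y,Y]^{l-1}}G_y(s)\,dy .$$
Then $\bar G$ is entire, $\bar G(0)=F_{l-1}(t)$, and $|\bar G|\le2F_{l-1}(t)$ on a fixed wedge.

For $s\in[T,2T]$ we have $F_l(t,s)\le\bar G(s)\le F_{l-1}(t)$. By induction on $l$, every $F_l$ is at most $Z$.

The difference $\bar G(s)-F_l(t,s)$ comes from the region $|y_l|>Y$. There $(S_l-y_l)^2\succeq(|y_l|-\sqrt{Dn})^2$. By (M1), the Gaussian tail bound and $s\ge1$,
$$0\le\bar G(s)-F_l(t,s)\le2e^{-n/2}Z .$$

Apply Lemma A.3(ii) to $\bar G$ with $x_0=3T/2$, $\ell=T/2$ and $x_1=0$. Suppose the values $F_l(t,\tau_j)$ are known to within $\varepsilon''Z$. We then obtain $F_{l-1}(t)$ with error at most
$$\big(2C\theta^p+C^p(\varepsilon''+2e^{-n/2})\big)Z .$$
This is at most $\varepsilon'Z$ for some $p=O(\log(2/\varepsilon'))$ and $\varepsilon''=(\varepsilon'/2)^{O(1)}$.

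**Conclusion.** The recursion has depth $r=O(1)$. So $F_0=Z$ is obtained to within $\varepsilon Z$ from $O(\log(2/\varepsilon))^r$ evaluations of $F_r$, each to relative error $(\varepsilon/2)^{O(1)}$.

Taking $\eta'=\eta\,(2n/\varepsilon)^{-C}$ and a union bound proves (i). Computing the coefficients deterministically proves (ii). ∎
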